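\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[The ionization conjecture for relativistic atoms]{The ionization conjecture\\ for relativistic atoms and molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ electrons with kinetic energy $\sqrt{-c^2\Delta+c^4}-c^2$ and full Coulomb repulsion in the field of a nucleus of charge $Z$. For all couplings up to and including the critical one, $Z/c=2/\pi$, we prove that a ground state exists only if $N\le Z+C$, with a universal constant $C$. The ionization energy and the radius of the neutral atom are bounded above and below by universal positive constants. For $M$ nuclei of total charge $Z$ we prove $N\le Z+CM$, provided no ball of radius $1/c$ carries a supercritical charge. The proof tests the eigenvalue equation with weights that solve an electrostatic problem determined by the positions of all electrons.
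\end{abstract}

\maketitle

\section{Introduction and main result}

\subsection*{Introduction}

Let $|p|=\sqrt{-\Delta}$. The Hardy inequality of Kato and Herbst \cite{He} says that
\begin{equation}\label{eq:kato}
\cL:=|p|-\frac{2}{\pi|x|}\ge0\qquad\text{in } L^2(\R^3),
\end{equation}
and the constant $2/\pi$ cannot be increased. This inequality decides how heavy a relativistic atom can be. Let $c\in(0,\infty]$ be the speed of light and
$$
T=\sqrt{c^2|p|^2+c^4}-c^2\quad\text{if }c<\infty,\qquad T=\tfrac12|p|^2\quad\text{if }c=\infty .
$$
The Chandrasekhar operator for $N$ electrons and $M$ nuclei, with charges $Z_m>0$ and positions $R_m\in\R^3$, is
$$
H_N=\sum_{j=1}^N\big(T_j-V(x_j)\big)+\sum_{j<k}\frac1{|x_j-x_k|},\qquad V(x)=\sum_{m=1}^M\frac{Z_m}{|x-R_m|},
$$
acting in $\bigwedge^NL^2(\R^3;\C^2)$. Put $Z=\sum_mZ_m$. For an atom, $H_N$ is bounded below precisely when $Z\le2c/\pi$. We always take the Friedrichs extension from $C_c^\infty$, and we write $E_N=\inf\operatorname{spec}H_N$ and $E_0=0$.

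When $Z/c$ is of order one, the attraction is not a small perturbation of $T$ near the nucleus. This led Frank, Merz and Siedentop \cite{FMS} to compare the Sobolev norms generated by operators like $\cL$ with the usual ones. Their theorem underlies the proof of the strong Scott conjecture for $H_N$ in \cite{FMSS}; see also \cite{FMSrev,FM}. These works describe the innermost electrons of a heavy atom.

The central question about the outermost electrons is the \emph{ionization conjecture} \cite{Si,LSe}. It asserts that the number of extra electrons an atom can bind, its ionization energy and its radius all stay bounded as $Z\to\infty$. Lieb \cite{Li} proved that binding requires $N<2Z+M$, and his method covers relativistic kinetic energies. For atoms with $c=\infty$ this was improved in \cite{LSST,FS,SSS,Na}, for large $Z$ to $N\le Z+O(Z^{5/7})$. Solovej \cite{So} proved the conjecture in Hartree--Fock theory, and Dall'Acqua and Solovej \cite{DS} did so in relativistic Hartree--Fock theory at subcritical coupling.

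For the nonrelativistic many-body operator, a solution was recently announced by OpenAI \cite{OAI}. According to the account in \cite[Section 9.2.2]{Xi}, it gives $N\le Z+CM$ and also treats the radius of neutral atoms. We know that work only through this account and use nothing from it. For the relativistic many-body operator, the bounds on $N-Z$ known to us all grow like a power of $Z$; see \cite{Li,Iv}.

\subsection*{Main result}

We prove the ionization conjecture for $H_N$, uniformly in $c$. Let $\zeta=\sum_mZ_m\delta_{R_m}$. All balls are open. If $c<\infty$, we assume throughout that
\begin{equation}\label{eq:ass}
\zeta\big(B(x,1/c)\big)\le2c/\pi\qquad\text{for all }x\in\R^3 .
\end{equation}

\begin{theorem}[Bounded excess charge]\label{thm:main}
There is a universal constant $C$ such that, whenever $E_N$ is an eigenvalue of $H_N$,
$$
N\le Z+CM .
$$
\end{theorem}

We write $X\lesssim Y$ if $X\le CY$ with a universal constant, and $X\sim Y$ if also $Y\lesssim X$. Any further dependence is shown by a subscript, as in $\lesssim_\eps$ or $C_\eps$. The symbols $\wedge$ and $\vee$ between numbers denote minimum and maximum.

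\begin{remark}
For an atom, \eqref{eq:ass} is the condition $Z\le 2c/\pi$, so every atom for which $H_N$ is bounded below is covered. For a molecule, \eqref{eq:ass} holds if all $Z_m\le2c/\pi$ and the nuclei are at least two Compton lengths $1/c$ apart. We do not treat tighter supercritical clusters. For $c=\infty$ there is no restriction, and we recover the bound of \cite{OAI}.
\end{remark}

\begin{remark}
The theorem is false for bosons \cite{BL}. The Pauli principle is needed for exactly one term in the proof, the one containing $\gamma$ in \eqref{eq:removal}. We do not compute $C$.
\end{remark}

\subsection*{Ingredients in the proof}

Lieb's argument, which builds on an idea of Benguria, multiplies the eigenvalue equation by the weight $|x_j|$ and then removes the $j$-th electron. We let the weights depend on the whole configuration $X=(x_1,\dots,x_N)$. Regarded as charges sitting on the electrons, they approximate the equilibrium charge of a conductor: their potential is at most one everywhere and close to one at most electrons. The weighted Coulomb terms then add up to at least $N-Z$, apart from an error which the kinetic energy can absorb.

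Let $\Psi$ be a normalized ground state of $H_N$, let $\E$ denote expectation with respect to $|\Psi|^2$, and put $\mu=E_{N-1}-E_N$. Placing one electron far away shows that $\mu\ge0$.

For a parameter $0<\eps\le1/100$, to be fixed later, we define
$$
r_0(x)=\sup\{t>0:\ t\,\zeta(B(x,t))\le2/\pi\},\qquad r=r_0\vee(\eps^2c)^{-1},\qquad \ell=\eps r .
$$
The function $r$ is $1$-Lipschitz and bounded away from zero, and
\begin{equation}\label{eq:r}
r(x)\ge\min_m|x-R_m|,\qquad \zeta\big(B(x,2r(x))\big)\ge\frac1{\pi r(x)},\qquad c\,\ell(x)\ge\frac1\eps .
\end{equation}
Choose a maximal family of disjoint balls $B(y_i,\ell(y_i)/3)$, $i\ge1$, and put $r_i=r(y_i)$, $\ell_i=\ell(y_i)$. The balls $B(y_i,\ell_i)$ cover $\R^3$, and the balls $B_i=B(y_i,3\ell_i)$ have universally bounded overlap. By the first inequality in \eqref{eq:r},
\begin{equation}\label{eq:count}
\#\{i:\ t\le r_i\le2t\}\lesssim_\eps M\qquad\text{for all }t>0 .
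\end{equation}
Fix a smooth $\chi$ with $\one_{B(0,1)}\le\chi\le\one_{B(0,2)}$ and a smooth radial probability density $g$ supported in $B(0,1)$. With $\chi_i=\chi((\cdot-y_i)/\ell_i)$ and $g_i=\ell_i^{-3}g(\cdot/\ell_i)$, we associate to $X$ the quantities
$$
n_i=\sum_j\chi_i(x_j)^2,\qquad \sigma_i(x)=\sum_j\chi_i(x_j)^2g_i(x-x_j),\qquad \varphi(x)=V(x)-\sum_j\frac1{|x-x_j|}.
$$
Thus $\sigma_i$ is supported in $B_i$ and has integral $n_i$. We also put
$$
\tau(k)=k^2\wedge ck,\qquad \tau_i=\tau(n_i^{1/3}/\ell_i),\qquad b=r^{-3}\wedge c^{3/2},\qquad b_i=b(y_i),
$$
with $\tau(k)=k^2$ if $c=\infty$. Finally, the localization error of a scalar or vector valued function $G$ of $X$ is
$$
\Gamma(G)(X)=\frac12\sum_k\int_{\R^3}\nu(z)\,\big|G(x_1,\dots,x_k+z,\dots,x_N)-G(X)\big|^2dz,\qquad \nu(z)=\frac{c^3K_2(c|z|)}{2\pi^2|z|^2},
$$
where $K_2$ is the modified Bessel function. For $c=\infty$ we set $\Gamma(G)=\frac12|\nabla G|^2$.

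\begin{proposition}[Removing an electron]\label{prop:removal}
There is a universal $\gamma>0$ such that for every $i$ and every real, bounded, symmetric Lipschitz function $F$ of $X$,
\begin{equation}\label{eq:removal}
\E\Big[F^2\Big(\mu n_i+\gamma n_i\tau_i-\int\sigma_i\varphi\Big)\Big]
\le\Big(\frac{C}{\ell_i}+\frac{C_\eps}{\ell_i^2}\Big)\E[F^2n_i]+\sum_j\E\,\Gamma\big(\chi_i(x_j)F\big).
\end{equation}
\end{proposition}

The next statement says that few electrons lie in regions which are denser than Thomas--Fermi theory allows.

\begin{proposition}[Overfull balls]\label{prop:overfull}
There is a universal $A$ such that
$$
\sum_i\E\big[n_i\,\one(n_i>2\vee A\eps b_i)\big]\lesssim_\eps M .
$$
\end{proposition}

The last ingredient supplies the weights. For a function $w$ on $\R^3$, let $w_i$ be its mean over $B_i$.

\begin{proposition}[Equilibrium weights]\label{prop:weights}
There are universal $\kappa,\eps_0>0$ with the following property. Let $\eps\le\eps_0$, let $\lambda_i\ge0$ be numbers independent of $X$, and define $a_i$ by
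\begin{equation}\label{eq:a}
\frac1{a_i}=\frac1{\ell_i^2}+\frac{1+n_i}{\kappa\ell_i}+\lambda_i .
\end{equation}
For every $X$ there is a unique continuous function $w$ on $\R^3$ with
\begin{equation}\label{eq:w}
w=1-|x|^{-1}*\sum_if_i\sigma_i,\qquad f_i:=a_iw_i .
\end{equation}
It satisfies $0<w\le1$ and $|\nabla w|\lesssim w/\ell$. Each $\sqrt{f_i}$ is a bounded, symmetric Lipschitz function of $X$, and
\begin{gather}
\sum_{i,j}\Gamma\big(\chi_i(x_j)\sqrt{f_i}\big)\lesssim\sum_iw_in_i,\label{eq:fisher}\\
\sum_i\frac{w_i}{r_i}\lesssim_\eps\cG:=\int w\,d\zeta+\sum_iw_in_i .\label{eq:gain}
\end{gather}
\end{proposition}

The essential estimate is \eqref{eq:fisher}. Moving one electron changes every weight, but the total cost is controlled by the value of $w$ at that electron.

We now deduce the theorem from these three propositions.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The choice $\lambda_i=0$ suffices here, but for later use we allow $0\le\lambda_i\le r_i^{-4}\wedge c^2$. Let $\Omega=\sum_if_in_i$. We shall prove
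\begin{equation}\label{eq:master}
N-Z+\mu\,\E\Omega+\tfrac12\,\E\cG\le CM+C\,\E\sum_iw_i\ell_i^3\lambda_i^{3/2}.
\end{equation}

By \eqref{eq:w},
$$
-\sum_if_i\int\sigma_i\varphi=\sum_j\big(1-w(x_j)\big)-\int(1-w)\,d\zeta=N-Z+\int w\,d\zeta-\sum_jw(x_j).
$$
Apply \eqref{eq:removal} with $F^2=f_i$ and sum over $i$. This is legitimate, because the terms with $\mu$ and $\gamma$ are nonnegative and the other series are absolutely bounded, uniformly in $X$. Since $w\sim w_i$ on $B_i$, we have $\sum_jw(x_j)\lesssim\sum_iw_in_i$. Using also $f_i/\ell_i\le\kappa w_i$ and \eqref{eq:fisher}, and adding $\E\sum_iw_in_i$ to both sides, we obtain
\begin{equation}\label{eq:sum}
N-Z+\mu\,\E\Omega+\E\cG\le\E\sum_if_in_i\Big(\frac{C_1}{a_i}+\frac{C_\eps}{\ell_i^2}-\gamma\tau_i\Big),
\end{equation}
where $C_1$ does not depend on $\eps$.

If $1\le n_i\le A\eps b_i$, then
$$
\frac{1+n_i}{\ell_i\tau_i}\le2\Big(\ell_in_i^{1/3}\vee\frac{n_i^{2/3}}c\Big)\lesssim\eps^{2/3}.
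$$
Fix $\eps\le\eps_0$ so small that $C_1(1+n_i)/(\kappa\ell_i)\le\gamma\tau_i/2$ for these $n_i$. It is now a universal constant. Next, if $k>2$ and $n_i\ge k(1+\ell_i^3\lambda_i^{3/2})$, then $\tau_i\ge k^{1/3}(\ell_i^{-2}\vee\lambda_i)$, because $\ell_i^{-2}\vee\lambda_i\le c^2$. In view of \eqref{eq:a}, we can therefore fix $k$ such that the $i$-th term in \eqref{eq:sum} is nonpositive whenever
$$
k(1+\ell_i^3\lambda_i^{3/2})\le n_i\le A\eps b_i .
$$
In all cases this term is at most $Cw_in_i$. By Proposition \ref{prop:overfull} and $w_i\le1$, the right side of \eqref{eq:sum} is at most a constant times
$$
M+\E\sum_iw_i\ell_i^3\lambda_i^{3/2}+\E\sum_iw_i\,(n_i\wedge1).
$$

We split the last sum at $r_i=t$. By \eqref{eq:gain}, the terms with $r_i<t$ contribute at most $Ct\cG$. For a small universal $t$ this is absorbed by $\frac12\E\cG$. If $r_i\ge t$, then $1/a_i\lesssim(1+n_i)/r_i$, so that $w_i(n_i\wedge1)\lesssim f_in_i/r_i$. By \eqref{eq:r}, some nucleus is within distance $2r_i$ of every point of $B_i$. Hence
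$$
\sum_i\frac{f_in_i}{2r_i}\le\sum_m\big(1-w(R_m)\big)\le M .
$$
This proves \eqref{eq:master}, and the theorem follows.
\end{proof}

Propositions \ref{prop:removal}, \ref{prop:overfull} and \ref{prop:weights} are proved in Sections \ref{sec:removal}, \ref{sec:insertion} and \ref{sec:weights}. There $\eps$ is again a free parameter.

\subsection*{Applications}

The two nonnegative terms discarded in \eqref{eq:master} give the other parts of the ionization conjecture. They also give the correct dependence on the degree of ionization.

\begin{theorem}[Ionization energies and radii]\label{thm:atom}
Let $M=1$, $R_1=0$ and $1\le Z\le2c/\pi$. Then $H_N$ has a ground state for $1\le N\le Z$, and the following holds with a universal $\eta>0$.
\begin{enumerate}
\item If $(1-\eta)Z\le N\le Z$, then
$$
E_{N-1}-E_N\sim(Z-N+1)^{4/3}.
$$
\item If $N=Z$, then every normalized ground state satisfies
$$
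\E\max_j|x_j|\sim1 .
$$
\end{enumerate}
\end{theorem}

The exponent $4/3$ is the one predicted by Thomas--Fermi theory. The proof is in Section~\ref{sec:atom}.

\section{Removing an electron}\label{sec:removal}

In this section we prove Proposition \ref{prop:removal}. For $c<\infty$ one has $\langle u,Tu\rangle=\frac12\iint\nu(x-y)|u(x)-u(y)|^2\,dx\,dy$; see \cite[Theorem 7.12]{LL}. Since $K_2(t)\lesssim t^{-2}e^{-t/2}$,
\begin{equation}\label{eq:nu}
\nu(z)\lesssim c|z|^{-4}e^{-c|z|/2},\qquad\int\nu(z)|z|^2e^{c|z|/4}\,dz\lesssim1 .
\end{equation}
Expanding the square gives the localization formula (compare \cite{LY})
\begin{equation}\label{eq:ims}
\sum_l\langle G_l\Phi,H_NG_l\Phi\rangle\le\operatorname{Re}\langle|G|^2\Phi,H_N\Phi\rangle+\int\Gamma(G)|\Phi|^2
\end{equation}
for $\Phi\in C_c^\infty$ and bounded $G=(G_l)$ with real Lipschitz components. It also holds for $c=\infty$.

Here we regard $H_N$ as a form on the full tensor product. It commutes with permutations, so $\Psi$ remains an eigenfunction there. Formula \eqref{eq:ims} for the pair $(G,\sqrt{K-G^2})$, with $K$ large, shows that a bounded scalar Lipschitz function $G$ acts boundedly on the form domain. Consequently,
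\begin{equation}\label{eq:gs}
\langle G\Psi,(H_N-E_N)G\Psi\rangle\le\E\,\Gamma(G).
\end{equation}
Our final lower bounds on the left side will be expectations of bounded functions of $X$. In deriving them we may thus replace $\Psi$ by antisymmetric approximants in $C_c^\infty$.

Let $V_y$ be the potential of the nuclei in $B(y,r(y))$. Then $V^y=V-V_y$ is harmonic in this ball.

\begin{lemma}[Nearby nuclei]\label{lem:onebody}
There is a $C_\eps$ such that $h_y=T-V_y+C_\eps r(y)^{-2}$ satisfies, for every ball $B$ and every $\lambda\ge0$,
$$
\Tr(h_y-\lambda\one_B)_-\lesssim|B|\,\big(\lambda^{5/2}+c^{-3}\lambda^4\big).
$$
In particular, $h_y\ge0$.
\end{lemma}

\begin{proof}
We use the inequality of Daubechies \cite{Da} and the Hardy--Lieb--Thirring inequality of Frank, Lieb and Seiringer \cite{FLS}. For $W\ge0$ they read
$$
\Tr(T-W)_-\lesssim\int\big(W^{5/2}+c^{-3}W^4\big),\qquad\Tr(\cL-W)_-\lesssim\int W^4 .
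$$
Write $r=r(y)$.

\emph{Case $r=r_0(y)$.} The charge in $B(y,r)$ is at most $2/(\pi r)$, so $V_y\le|p|/r$ by \eqref{eq:kato}. Since $T\ge\tau(|p|)/3$ and $cr\ge6$, we get $V_y\le T/2+Cr^{-2}$. The claim follows from Daubechies' inequality.

\emph{Case $r=(\eps^2c)^{-1}$.} Take a partition of unity $\sum_l\theta_l^2=1$ with $\sum_l|\nabla\theta_l|^2\lesssim c^2$, subordinate to balls $D_l$ of radius $1/(2c)$ with bounded overlap. Let $V^{(l)}$ be the potential of the nuclei in the concentric ball of radius $1/c$. By \eqref{eq:ass} we have $\zeta(B(y,r))\lesssim_\eps c$, and so $V_y\le V^{(l)}+C_\eps c^2$ on $D_l$. Localization and $T\ge c|p|-c^2$ give
$$
T-V_y\ge c\sum_l\theta_l\big(|p|-c^{-1}V^{(l)}\big)\theta_l-C_\eps c^2 ,
$$
and $c^2=\eps^{-4}r^{-2}$. Again by \eqref{eq:ass}, $|p|-c^{-1}V^{(l)}$ dominates a convex combination of translates of $\cL$. As $\Tr(\cdot)_-$ is convex, this operator obeys the Hardy--Lieb--Thirring inequality. Apply it with $W=c^{-1}\lambda\one_{B\cap D_l}$ and sum over $l$.
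\end{proof}

The localization in the second case also shows that \eqref{eq:ass} makes $H_N$ bounded below.

\begin{proof}[Proof of Proposition \ref{prop:removal}]
Put $\Phi=F\Psi$ and $h=h_{y_i}$. If $\chi_i(x_j)\ne0$, Newton's theorem gives
$$
-V^{y_i}(x_j)+\sum_{k\ne j}\frac1{|x_j-x_k|}\ge-(g_i*\varphi)(x_j)-\frac C{\ell_i}.
$$
The function $\chi_i(x_j)\Phi$ is antisymmetric in the other $N-1$ particles, and on these $H_{N-1}\ge E_N+\mu$. Therefore \eqref{eq:gs} yields
\begin{align*}
\sum_j\E\,\Gamma\big(\chi_i(x_j)F\big)&\ge\sum_j\langle\chi_i(x_j)\Phi,h_j\chi_i(x_j)\Phi\rangle\\
&\quad+\E\Big[F^2\Big(\mu n_i-\int\sigma_i\varphi-\frac{Cn_i}{\ell_i}-\frac{C_\eps n_i}{r_i^2}\Big)\Big].
\end{align*}

To bound the first sum on the right we use a local exclusion argument in the spirit of \cite{DL}, with the geometric localization described in \cite{Le}. By Lemma \ref{lem:onebody}, on antisymmetric functions of $k$ particles in $B_i$ one has $\sum_{j\le k}h_j\ge e(k)$, where
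$$
e(t)=\sup_{\lambda\ge0}\Big(\lambda t-C\ell_i^3\big(\lambda^{5/2}+c^{-3}\lambda^4\big)\Big)\ge\gamma\,t\,\tau(t^{1/3}/\ell_i),\qquad t\ge0 .
$$
For $S\subset\{1,\dots,N\}$ put $\pi_S=\prod_{k\in S}\chi_i(x_k)^2\prod_{k\notin S}(1-\chi_i(x_k)^2)$. Then $\sum_S\pi_S=1$ and $\sum_S|S|\pi_S=n_i$. Since $h_j$ commutes with functions of the other variables, and since $e$ is convex,
\begin{align*}
\sum_j\langle\chi_i(x_j)\Phi,h_j\chi_i(x_j)\Phi\rangle&=\sum_S\sum_{j\in S}\langle\sqrt{\pi_S}\,\Phi,h_j\sqrt{\pi_S}\,\Phi\rangle\\
&\ge\int\sum_S\pi_S\,e(|S|)\,|\Phi|^2\ge\E\big[F^2e(n_i)\big].
\end{align*}
This gives \eqref{eq:removal}.
\end{proof}

\section{Inserting an electron}\label{sec:insertion}

We turn to Proposition \ref{prop:overfull}. The idea is to take an electron out and put it back at a uniformly distributed point of a ball centered at its old position. This preserves the attraction to distant nuclei and lowers the repulsion. The next lemma bounds the price in kinetic energy. Let
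$$
\cN_y=\sum_k\exp\Big(-\frac c4\Big(|x_k-y|-\frac{r(y)}2\Big)_+\Big).
$$
For $c=\infty$ this means the number of $k$ with $|x_k-y|\le r(y)/2$.

\begin{lemma}[Insertion]\label{lem:insertion}
Let $y\in\R^3$, $r=r(y)$, $|x-y|\le r/50$ and $0<s\le r/10$. On antisymmetric functions of $N-1$ particles,
$$
H_{N-1}-V^y(x)+\sum_{k=1}^{N-1}\Big(\frac1{|x-x_k|}\wedge\frac6r\Big)+C\tau(1/s)\Big(1+\frac{s^3}{r^3}\,\cN_y\Big)\ge E_N .
$$
Here $E_N$ need not be an eigenvalue.
\end{lemma}

\begin{proof}
Let $\Phi\in C_c^\infty$ be antisymmetric, let $z\in B(x,r/4)$, and put $\delta=s\wedge\min_k|x_k-z|$. Choose a smooth $\theta$ supported in $(0,2)$ with $\sum_{l\in\mathbb Z}\theta(\cdot-l)^2=1$, and set $\Theta_l=\theta(\log_2\delta-l)$. On the support of $\Theta_l$ we have $2^l<\delta<2^{l+2}$, so the state $\Theta_l\Phi$ has no electron in $B(z,2^l)$.

Let $u_l$ be a normalized smooth orbital, radial about $z$ and supported in this ball, with $\langle u_l,Tu_l\rangle\lesssim\tau(2^{-l})$. We use the antisymmetrized product of $u_l$ and $\Theta_l\Phi$ as a trial state for $H_N$. Since $\Theta_l\Phi$ is orthogonal to $u_l$ in every variable, the norm and the kinetic energy contain no exchange terms. Neither does the repulsion, since the supports are disjoint. As $B(z,s)\subset B(y,0.37\,r)$, Newton's theorem gives
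$$
E_N\|\Theta_l\Phi\|^2\le\Big\langle\Theta_l\Phi,\Big(H_{N-1}-V^y(z)+\sum_k\frac1{|z-x_k|}+C\tau(1/\delta)\Big)\Theta_l\Phi\Big\rangle .
$$

We sum over $l$ and use \eqref{eq:ims}. With $L(\xi)=\log_+(s/|\xi|)$ we have $\log(s/\delta)=\max_kL(x_k-z)$. Hence $\Gamma(\Theta)\lesssim\sum_k\Gamma(L)(x_k-z)$, where $\Gamma(L)$ refers to a single particle. It follows that
\begin{equation}\label{eq:ins}
E_N\le H_{N-1}-V^y(z)+\sum_k\frac1{|z-x_k|}+C\tau(1/s)+C\sum_kW(x_k-z),
\end{equation}
where $W(\xi)=\Gamma(L)(\xi)+\tau(1/|\xi|)\one(|\xi|<s)$.

It remains to average over $z\in B(x,r/4)$. The mean of $V^y(z)$ is $V^y(x)$, and that of $|z-x_k|^{-1}$ is at most $|x-x_k|^{-1}\wedge(6/r)$. Since $T\le\tau(|p|)$, $\|L\|^2\sim s^3$ and $\|\nabla L\|^2\sim s$,
$$
\int W=\langle L,TL\rangle+\int_{|\xi|<s}\tau(1/|\xi|)\,d\xi\lesssim s\wedge cs^2=s^3\tau(1/s).
$$
So the mean of $W(x_k-z)$ is at most $Cr^{-3}s^3\tau(1/s)$. This is the required bound if $|x_k-y|\le r/2$. Otherwise the distance $t$ from $x_k$ to $B(z,s)$ is at least $(r/8)\vee(|x_k-y|-r/2)$. Then $W(x_k-z)=0$ for $c=\infty$, while for $c<\infty$, by \eqref{eq:nu},
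$$
W(x_k-z)\lesssim s^3ct^{-4}e^{-ct/2}\lesssim s^3r^{-5}e^{-ct/4}.
$$
This suffices, since $r^{-2}\le\tau(1/s)$.
\end{proof}

For $\eps\le\beta\le1/100$ let $n_{y,\beta}=\sum_j\chi\big((x_j-y)/(\beta r(y))\big)^2$, and write $\|Y\|_q=(\E|Y|^q)^{1/q}$. The following is a many-body counterpart of the universal Sommerfeld bound, which plays a central role in \cite{So}.

\begin{lemma}[Local electron numbers]\label{lem:somm}
There is a $K\ge1$, depending only on $\eps$, such that for all $y\in\R^3$ and $q\ge2$,
$$
\|n_{y,\beta}\|_q\lesssim\beta\,\big(b(y)+Kq^3\big),\qquad\|\cN_y\|_q\lesssim b(y)+Kq^3 .
$$
If $r(y)\ge1$, then also $\E\big[n_{y,\beta}(n_{y,\beta}-1)_+\big]\lesssim_\eps1/r(y)$.
\end{lemma}

\begin{proof}
We abbreviate $r=r(y)$, $\varrho=\beta r$, $\tilde\chi=\chi((\cdot-y)/\varrho)$ and $n=n_{y,\beta}$.

\emph{Step 1. Moving one electron.} If $\tilde\chi(x_j)\neq0$, then at least $(n-1)_+$ other electrons are within distance $4\varrho$ of $x_j$. Thus
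$$
\sum_{k\ne j}\Big(\frac1{|x_j-x_k|}-\frac6r\Big)_+\ge\frac{(n-1)_+}{8\varrho}.
$$
Let $F=(n+q)^{q/2-1}$ and use \eqref{eq:gs} with $G=\tilde\chi(x_j)F$. We bound its left side from below by using $h_y\ge0$ for the $j$-th particle and Lemma \ref{lem:insertion}, with $x=x_j$, for the others. The terms $V^y(x_j)$ cancel. Summation over $j$ gives
$$
\E\Big[F^2n\Big(\frac{(n-1)_+}{8\varrho}-\frac{C_\eps}{r^2}-C\tau(1/s)\Big(1+\frac{s^3}{r^3}\cN_y\Big)\Big)\Big]\le\sum_j\E\,\Gamma\big(\tilde\chi(x_j)F\big).
$$
When one electron moves, the new values $n'$ and $F'$ satisfy $|n'-n|\le1$, $F'\sim F$ and $|F'-F|\lesssim qF|n'-n|/(n+q)$. Moreover, $\sum_k\Gamma(\tilde\chi)(x_k)\lesssim\varrho^{-2}\cN_y$ by \eqref{eq:nu}. Hence
$$
\sum_j\Gamma\big(\tilde\chi(x_j)F\big)\lesssim F^2\Big(1+\frac{nq^2}{(n+q)^2}\Big)\frac{\cN_y}{\varrho^2}\lesssim\frac{qF^2\cN_y}{\varrho^2},
$$
and we arrive at
\begin{equation}\label{eq:pair}
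\E\big[F^2n(n-1)_+\big]\lesssim\E\Big[F^2n\Big(\frac{C_\eps}r+\varrho\,\tau(1/s)\Big(1+\frac{s^3}{r^3}\cN_y\Big)\Big)\Big]+\frac q\varrho\,\E\big[F^2\cN_y\big].
\end{equation}

Let $Y=\|n+q\|_q$, let $\Lambda\ge1\vee\|\cN_y\|_q$, and take $s=r/(10\Lambda^{1/3})$. Since $n(n-1)_+\ge(n+q)^2-3q(n+q)$, H\"older's inequality turns \eqref{eq:pair} into
\begin{equation}\label{eq:Y}
Y^2\lesssim Y\Big(q+\frac{C_\eps}r+\beta\Big(\frac{\Lambda^{2/3}}r\wedge c\Lambda^{1/3}\Big)\Big)+\frac{q\Lambda}{\beta r}.
\end{equation}

\emph{Step 2. A covering estimate.} Put $\tilde b=b+Kq^3$ and
$$
S=1\vee\sup_{y'\in\R^3}\frac{\|n_{y',1/100}\|_q}{\tilde b(y')}\le N .
$$
We claim that
\begin{equation}\label{eq:cover}
\|\cN_y\|_q\lesssim S\,\tilde b(y).
\end{equation}
For every $x$ we have $\int\chi\big(100(x-y')/r(y')\big)^2r(y')^{-3}\,dy'\gtrsim1$. Where the integrand is nonzero, $|x-y'|\le(r+|y'-y|)/50$. If in addition $|y'-y|\ge3r/4$, then $|x-y|-r/2\ge|y'-y|/4$. By Minkowski's inequality,
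$$
\|\cN_y\|_q\lesssim S\int_{|y'-y|<3r/4}\frac{\tilde b(y')}{r(y')^3}\,dy'+S\int_{|y'-y|\ge3r/4}e^{-c|y'-y|/16}\,\frac{\tilde b(y')}{r(y')^3}\,dy' .
$$
In the first integral $r(y')\sim r$. The second one is absent for $c=\infty$. For $c<\infty$ we use $r(y')\ge1/c$ and $\tilde b(y')\le(cr)^3\tilde b(y)$, and the exponential compensates the factor $(cr)^3$. This proves \eqref{eq:cover}.

\emph{Step 3. Conclusion.} Write $\tilde b=\tilde b(y)$ and take $\Lambda=CS\tilde b$ in \eqref{eq:Y}. By the definition of $b$, one of the inequalities $1/r\le\tilde b^{1/3}$ and $c\le\tilde b^{2/3}$ holds. So the minimum in \eqref{eq:Y} is at most $CS^{2/3}\tilde b$. Since $1/r\le c$, in both cases $1/r\le\tilde b^{2/3}\le K^{-1/3}\tilde b$. Also $q\le(\tilde b/K)^{1/3}$. If $K$ is large enough in terms of $\eps$, we conclude that
$$
q+\frac{C_\eps}r\le\eps\tilde b,\qquad\frac{q\Lambda}{\beta r}\le\eps^2S\tilde b^2 .
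$$
Hence $Y\lesssim\beta S^{2/3}\tilde b$. Taking $\beta=1/100$ and the supremum over $y$ gives $S\lesssim S^{2/3}$, that is, $S\lesssim1$. This proves the first two assertions. The third follows from them and \eqref{eq:pair} with $q=2$ and $s=r/10$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:overfull}]
We have $n_i=n_{y_i,\eps}$, so $\|n_i\|_q\le C_0\eps(b_i+Kq^3)$ with a universal $C_0$. Let $A=2eC_0$. By \eqref{eq:count} it is enough to bound the $i$-th term by $C_\eps(r_i\wedge r_i^{-1})$.

For $r_i\ge1$ this follows from the last assertion of Lemma \ref{lem:somm}. Let $r_i<1$. Then $b_i\ge1/r_i$, since $c\ge1/r_i$. If $b_i<8K$, we have $\E n_i\lesssim_\eps1\lesssim_\eps1/b_i$. If $b_i\ge8K$, take $q=(b_i/K)^{1/3}$ to get
$$
\E\big[n_i\one(n_i>A\eps b_i)\big]\le(A\eps b_i)^{1-q}\|n_i\|_q^q\le A\eps b_i\,e^{-q}\lesssim_\eps1/b_i .
$$
Both cases give the required bound.
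\end{proof}

\section{Equilibrium weights}\label{sec:weights}

This section contains the proof of Proposition \ref{prop:weights}, which is a statement of potential theory. Let $\psi_i=|B_i|^{-1}\one_{B_i}$. Given functions $s_i\ge0$, all but finitely many of them zero, consider
$$
\mathcal Au=-\Delta u+\sum_is_iu_i,\qquad u_i=\int\psi_iu .
$$
The nonlocal term has the wrong sign for the usual proof of the maximum principle. We show that the principle holds nevertheless if the $s_i$ are small.

\begin{lemma}[Maximum principle]\label{lem:max}
There is a universal $\kappa_0\in(0,1)$ such that the following holds if $s_i\le\kappa_0\ell_i\psi_i$ for all $i$.
\begin{enumerate}
\item For $t\in\R$ and bounded $\rho$ of compact support there is a unique continuous $u$ with $\mathcal Au=\rho$ and $u\to t$ at infinity. If $t\ge0$ and $\rho\ge0$, then $u\ge0$.
\item The solution $w$ for $t=1$, $\rho=0$ satisfies $0<w\le1$ and $|\nabla w|\lesssim w/\ell$.
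\item The solution $v$ for $t=0$, $\rho=\psi_l$ satisfies
$$
\sum_iv_i\int s_i\le1,\qquad v\lesssim\frac{w}{\ell_lw_l}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (1) and (2) under the weaker assumption $s_i\le2\kappa_0\ell_i\psi_i$.

Let $J=\{i:s_i\neq0\}$ and $U=\sum_{i\in J}\ell_i\psi_i$, so that $U\lesssim\ell^{-2}$. Let $G$ be the Green's function of $-\Delta+U$ on $\R^3$. The function $h=1-GU$ solves $(-\Delta+U)h=0$ and tends to $1$ at infinity. Hence $\inf h>0$, that is, $\sup GU<1$. The problem in (1) is equivalent to
$$
u=th+G\rho+Pu,\qquad P(x,y)=\sum_{i\in J}\big(\ell_iG(x,y)-(Gs_i)(x)\big)\psi_i(y).
$$
For fixed $x$, the function $G(x,\cdot)$ is a nonnegative supersolution of $-\Delta+C\ell_i^{-2}$ in $B(y_i,9\ell_i)$. The mean value inequality for this operator gives $(G\psi_i)(x)\lesssim G(x,y)$ for all $y\in B_i$. For small $\kappa_0$, therefore,
\begin{equation}\label{eq:P}
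\tfrac12G(x,y)U(y)\le P(x,y)\le G(x,y)U(y).
\end{equation}
So $P$ preserves positivity and is a strict contraction on bounded continuous functions. The Neumann series proves (1).

In (2) we have $w\ge h>0$, and $w\le1$ because $w$ is subharmonic. Put $\tilde w=h+G(Uw)$. By \eqref{eq:P}, $\tilde w/2\le w\le\tilde w$, and thus
$$
0\le\Delta\tilde w=U(\tilde w-w)\lesssim\ell^{-2}\tilde w .
$$
Harnack's inequality for $\tilde w$ shows that $w\sim w(x)$ on $B(x,10\ell(x))$. Consequently $0\le\Delta w\lesssim\ell^{-2}w$, and the interior gradient estimate gives $|\nabla w|\lesssim w/\ell$.

In (3) we have
$$
0\le v=\frac1{4\pi|x|}*\Big(\psi_l-\sum_is_iv_i\Big)\lesssim\frac1{\ell_l}.
$$
Multiplying by $|x|$ and letting $|x|\to\infty$ gives the first inequality. For the second, let $w'>0$ be the solution in (2) with $s_l$ replaced by $s_l+\kappa_0\ell_l\psi_l$. By uniqueness,
$$
w-w'=\kappa_0\ell_lw'_l\,v .
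$$
Averaging over $B_l$ gives $w_l\lesssim w_l'$. Hence $v\le w/(\kappa_0\ell_lw_l')\lesssim w/(\ell_lw_l)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weights}]
We have $\sigma_i\lesssim n_i\psi_i$ and $a_i(1+n_i)\le\kappa\ell_i$. For a small universal $\kappa$, Lemma \ref{lem:max} therefore applies to $s_i=4\pi a_i\sigma_i$ and gives $w$ with the stated bounds. Locally in $X$, \eqref{eq:w} reduces to a finite, uniquely solvable linear system with smooth coefficients. So $w$ depends smoothly on $X$, and it is clearly symmetric in $X$.

\emph{Step 1. Proof of \eqref{eq:fisher}.} Fix $k$ and let $\partial$ be the derivative with respect to one coordinate of $x_k$. Put $\ell_*=\ell(x_k)$ and $I=\{l:x_k\in B_l\}$. The set $I$ has bounded cardinality, and for $l\in I$,
$$
\ell_l\sim\ell_*,\qquad f_l\le\ell_l^2w_l\lesssim\ell_*^2\,w(x_k).
$$
For $l\notin I$ both $\partial a_l$ and $\partial\sigma_l$ vanish, while for $l\in I$,
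$$
|\partial\log a_l|\lesssim\frac1{\ell_*(1+n_l)},\qquad|\partial s_l|\lesssim\frac{a_l}{\ell_*}\,\psi_l .
$$
Differentiating $\mathcal Aw=0$ gives $\mathcal A\,\partial w=-\sum_{l\in I}w_l\,\partial s_l$, and $\partial w$ vanishes at infinity. By part (1) of Lemma \ref{lem:max},
$$
|\partial w|\lesssim\ell_*^{-1}\sum_{l\in I}f_l\,v^{(l)},
$$
where $v^{(l)}$ is the function in part (3). The two inequalities there, and $a_l\le\kappa\ell_l$, yield
\begin{equation}\label{eq:dw}
\frac{|\partial w|}w\lesssim\frac1{\ell_*}\quad\text{on }\R^3,\qquad\sum_ia_in_i|\partial w_i|\lesssim\ell_*\,w(x_k).
\end{equation}
In particular $|\partial\log f_i|\lesssim1/\inf\ell$. As $f_i\le\ell_i^2$, the function $\sqrt{f_i}$ is bounded and Lipschitz.

Consider the vector $\mathbf F=(\chi_i(x_j)\sqrt{f_i})_{i,j}$. Multiplying the two bounds in \eqref{eq:dw}, we find
$$
|\partial\mathbf F|^2\lesssim\sum_{l\in I}f_l\Big(\frac1{\ell_*^2}+n_l|\partial\log a_l|^2\Big)+\sum_ia_in_i\frac{|\partial w_i|^2}{w_i}\lesssim w(x_k).
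$$
For $c=\infty$ this gives $\Gamma(\mathbf F)\lesssim\sum_kw(x_k)$.

Let $c<\infty$. By \eqref{eq:dw} and $|\nabla w|\lesssim w/\ell$, the total derivative of $\log w(x_k)$ with respect to $x_k$ is at most $C/\ell_*\le C\eps c$. We choose $\eps_0$ so that this is at most $c/4$. Integration along a segment then gives
$$
\big|\mathbf F(\dots,x_k+z,\dots)-\mathbf F(X)\big|^2\lesssim|z|^2e^{c|z|/4}\,w(x_k),
$$
and \eqref{eq:nu} again implies $\Gamma(\mathbf F)\lesssim\sum_kw(x_k)$. Since $\sum_kw(x_k)\lesssim\sum_iw_in_i$, this is \eqref{eq:fisher}.

\emph{Step 2. Proof of \eqref{eq:gain}.} It suffices to show that $\int wr^{-4}\lesssim_\eps\cG$. Let
$$
D(x)=\min_z\big(|x-z|^2+144\,r(z)^2\big),
$$
and let $z=z(x)$ be a minimizer. Then $r^2/2\le D\le144\,r^2$. The function $D-|x|^2$ is concave, so $\Delta D\le6$ in the sense of distributions. Also $\nabla D=2(x-z)$ almost everywhere. With $\Sigma=\{x:|x-z|\le24\,r(z)\}$ we obtain
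$$
\Delta\frac1D\ge\frac{8|x-z|^2-6D}{D^3}\ge\frac{2}{5D^2}-\frac{7}{D^2}\,\one_\Sigma .
$$
We test this against $w$. There is no contribution from infinity, since $1/D=O(|x|^{-2})$ and $\nabla w=O(|x|^{-2})$. As $\Delta w=4\pi\sum_if_i\sigma_i$,
$$
\int\frac w{r^4}\lesssim\sum_i\frac{f_in_i}{r_i^2}+\int_\Sigma\frac w{r^4}.
$$
The sum is at most $\sum_iw_in_i$.

Let $x\in\Sigma$. By minimality of $z$, we have $r\ge r(z)$ on the segment from $z$ to $x$. For $z'\in B(z,2r(z))$ we have $|x-z'|^2\le|x-z|^2+100\,r(z)^2$, so minimality also gives $r(z')\ge r(z)/2$. For these $z'$ it follows that $|x-z'|\le52\,r(z')$ and $r(z')\sim r(x)$. Integrating $|\nabla\log w|\lesssim1/\ell$ from $x$ via $z$ to $z'$ gives $w(x)\lesssim_\eps w(z')$. Since $\zeta(B(z,2r(z)))\gtrsim1/r(z)$ by \eqref{eq:r}, we conclude that
$$
\frac{w(x)}{r(x)^4}\lesssim_\eps\int\one\big(|x-z'|\le52\,r(z')\big)\frac{w(z')}{r(z')^3}\,d\zeta(z').
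$$
Integration over $x\in\Sigma$ gives $\int_\Sigma wr^{-4}\lesssim_\eps\int w\,d\zeta$, as required.
\end{proof}

\section{Ionization energies and radii}\label{sec:atom}

We finish with the application to atoms. We keep the value of $\eps$ chosen in the proof of Theorem \ref{thm:main}. For a nucleus at the origin, $r(x)=|x|\vee r(0)$ and $r(0)\sim1/Z$.

\begin{proof}[Proof of Theorem \ref{thm:atom}]
Let $1\le N\le Z$ and $d=Z-N+1$.

\emph{Step 1. If $\mu>0$, then $H_N$ has a ground state.} This is the HVZ theorem; we recall the argument to include the critical coupling. For $c<\infty$, \cite[Theorem 1.1]{FMS} with $s=1/2$ gives
$$
\big\||p|^{1/4}u\big\|^2\lesssim\big\|\cL^{1/4}u\big\|^2\le\langle u,(\cL+1)u\rangle,\qquad u\in C_c^\infty(\R^3).
$$
Since $T-V\ge c\cL-c^2$, the form domain of $H_N$ embeds into $H^{1/4}(\R^{3N})$, and so locally compactly into $L^2$. The same is true for $c=\infty$. Normalize the functions $\prod_j\chi(x_j/R)$ and $1-\chi(x_j/R)$, $1\le j\le N$, to a quadratic partition of unity $J_0,\dots,J_N$. By \eqref{eq:ims},
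$$
H_N\ge E_{N-1}-\mu J_0^2-O(1/R).
$$
As $J_0^2$ is relatively form compact, there is no essential spectrum below $E_{N-1}$.

\emph{Step 2. Lower bound on $\mu$.} Suppose that $N=1$ or that $H_{N-1}$ has a ground state. By Lemma \ref{lem:somm}, the expectation of $\cN_y$ in that state is at most $C(1+t^{-3})$ for $|y|=t\ge r(0)$. For such $y$ we have $V^y=V$. Apply Lemma \ref{lem:insertion} with $x=y$ and $s=\frac t{10}(1+t^{-3})^{-1/3}$, and average over the sphere $|y|=t$. By Newton's theorem,
$$
\mu\ge\frac dt-C\big(t^{-2}+t^{-4}\big).
$$
Taking for $t$ a large multiple of $d^{-1/3}$ gives $\mu\gtrsim d^{4/3}$. By Step 1 and induction, this bound and the existence of a ground state hold for all $N\le Z$.

\emph{Step 3. Upper bound on $\mu$.} Let
$$
u(x)=\frac Z{|x|}\Big(1+Z^{1/6}|x|^{1/2}\Big)^{-6}.
$$
This function is comparable to, and at most, $(Z/|x|)\wedge|x|^{-4}$. The second derivative of $(1+\sqrt t)^{-6}$ is at least $t^{-3/2}(1+\sqrt t)^{-7}$, and this implies $\Delta u\ge u^{3/2}-4\pi Z\delta_0$.

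Choose $\lambda_i=\beta u(r_i)$ with $0<\beta\le1$. Then $\lambda_i\le r_i^{-4}\wedge c^2$ and $a_iu(r_i)\le1/\beta$. Moreover $u\gtrsim u(r_i)$ on $B_i$, and the mean of $u$ over $B_i$ is at most $Cu(r_i)$. Testing the inequality for $\Delta u$ against $w$ gives
$$
\int wu^{3/2}\le4\pi Zw(0)+4\pi\sum_if_i\int u\sigma_i\lesssim\beta^{-1}\cG .
$$
Therefore
$$
\sum_iw_i\ell_i^3\lambda_i^{3/2}\lesssim\beta^{3/2}\int wu^{3/2}\lesssim\beta^{1/2}\cG .
$$
For a small universal $\beta$, the last term of \eqref{eq:master} can be absorbed, and we obtain
\begin{equation}\label{eq:atom}
\mu\,\E\Omega+\E\int wu^{3/2}\lesssim d .
\end{equation}
The mean of $w$ over the sphere $|x|=t$ is at least $1-\Omega/t$. Hence $\int wu^{3/2}\gtrsim(\Omega+Z^{-1/3})^{-3}$, and by Jensen's inequality
$$
\E\Omega+Z^{-1/3}\gtrsim d^{-1/3}.
$$
So there is a universal $\eta>0$ such that $\E\Omega\gtrsim d^{-1/3}$ for $d\le2\eta Z$. Then \eqref{eq:atom} gives $\mu\lesssim d^{4/3}$. This proves (1) for $Z\ge1/\eta$. For smaller $Z$ we use $\mu\le-\inf\operatorname{spec}(T-V)\lesssim Z^2$, which follows from Lemma \ref{lem:onebody} with $y=0$.

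\emph{Step 4. The radius.} Let $N=Z$, keep the weights of Step 3, and let $x_k$ be an electron of maximal distance from the origin. Suppose that $\ell(x_k)\ge1$. An index $i$ with $\chi_i(x_k)=1$ gives
$$
\Omega\ge f_in_i\gtrsim\ell(x_k)\,w(x_k).
$$
On the other hand, $|x|^{-1}*\psi_l\lesssim1/\ell$ on $\R^3$ for every $l$, so $1-w(x_k)\lesssim\Omega/\ell(x_k)$. Together these give $\ell(x_k)\lesssim\Omega$. Thus $\max_j|x_j|\lesssim1+\Omega$ for all $X$. The upper bound in (2) follows, since $\E\Omega\lesssim1/\mu\lesssim1$ by \eqref{eq:atom} and Step 2.

The charge $\sum_if_i\sigma_i$ is supported in a ball about the origin of radius $C(\max_j|x_j|+1/Z)$. Its potential is at most one, so $\Omega$ is at most this radius. As $\E\Omega\gtrsim1$ for large $Z$, the lower bound in (2) holds for $Z$ above a universal constant.

For bounded $Z$, note that $\langle\Psi,(T_1-V(x_1))\Psi\rangle\le E_N/N\le0$ and $c\ge1$. Lemma \ref{lem:onebody} with $y=0$, $B=B(0,t)$ and $\lambda=t^{-3/4}$ then gives $\E\one(|x_1|<t)\lesssim t^{3/4}$ for $t\le1$. Hence $\E|x_1|\gtrsim1$ in this case as well.
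\end{proof}

\end{document}
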